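\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{mathtools}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{mainthm}{Main theorem}
\newtheorem*{introthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\code}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Property (T) and Exponentially Many Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every integer $C$, there is a group with Kazhdan's property (T) that maps onto $\Alt(n)^{\times C^n}$ for all $n\ge5$. The proof uses expander codes to produce modules with relative property (T).

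We also show that every topologically finitely generated Cartesian product of alternating groups is the profinite completion of a group with property $(\tau)$, and that for large $n$ the groups $\Alt(n)^{\times f}$ with $f\le(n!)^{d-1-\delta}$ are expanders on $d$ generators. These last two results are optimal.
\end{abstract}
\maketitle

\section{Introduction}
A group with property (T) is finitely generated, and the Cayley graphs of its finite quotients are expanders. Both facts limit the number of ways in which it can map onto a given finite simple group. We study how severe these limits are for the alternating groups.

Kassabov~\cite{kassabov:alt} showed that the alternating groups are expanders for suitable generating sets of bounded size, and Ershov, Jaikin-Zapirain and Kassabov~\cite[Theorem~9.17]{ejk} realized all of them as quotients of one group with the weaker property $(\tau)$. Groups with property (T) and infinitely many alternating quotients came later: first $\mathrm{Aut}(F_5)$, by~\cite{kno} and~\cite{gilman}, and then the groups of polynomial automorphisms of Caprace and Kassabov~\cite{caprace-kassabov}. The degrees obtained in these examples form sparse sets.

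Multiplicities are bounded by a count that goes back to Hall~\cite{hall}: if $\Alt(n)^{\times f}$ is generated by $d$ elements and $n\ge5$, then $f\le(n!)^{d-1}$. Bartholdi and Kassabov~\cite{bk} constructed, for every $d$, a group with property (T) that maps onto $\Alt(n)^{\times f(n)}$ for infinitely many $n$, with $f(n)\approx\exp((\log n)^d)$. They asked whether $f(n)\approx\exp(n)$, or even just $\exp(n^\alpha)$ with $\alpha>0$, is possible for infinitely many $n$. We show that exponential multiplicities are possible, with any base and in all degrees at once:

\begin{mainthm}[= Corollary~\ref{coro:main}]
Let $f\colon\N\to\N$ satisfy $f(n)\le C^n$ for some constant $C$. Then there is a group with property (T) whose profinite completion is $\prod_{n\ge5}\Alt(n)^{\times f(n)}$. In particular, it maps onto $\Alt(n)^{\times f(n)}$ for every $n\ge5$.
\end{mainthm}

As far as we know, even a group with property (T) mapping onto every $\Alt(n)$ is new. Hall's count leaves room for $\log f(n)$ of order $n\log n$. We do not know whether property (T) allows this, and we explain the difficulty at the end of the article. For property $(\tau)$ and for expanders we do reach Hall's bound:

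\begin{introthm}[= Corollary~\ref{coro:tau}]
The product $\prod_{n\ge5}\Alt(n)^{\times f(n)}$ is the profinite completion of a finitely generated group with property $(\tau)$ if and only if $f(n)\le(n!)^C$ for some $C$ and all $n\ge5$.
\end{introthm}

\begin{introthm}[= Corollary~\ref{coro:expanders}]
For all $d\ge2$ and $\delta>0$ there is $\epsilon>0$ such that, for all large $n$ and all $1\le f\le(n!)^{d-1-\delta}$, the group $\Alt(n)^{\times f}$ has a generating $d$-tuple whose Cayley graph has spectral gap at least $\epsilon$.
\end{introthm}

The first of these answers a question of Kassabov and Nikolov~\cite[\S1]{kassabov-nikolov}, who proved the same statement without property $(\tau)$. With $(\tau)$, they report it for $f(n)<n^{\log n}$, and an argument for $f(n)=n^{(\log n)^d}$ is outlined in~\cite{bk}. The second answers a question of Jezernik~\cite[Question~1.12]{jezernik}, who asked whether any fixed positive power of $n!$ can be attained; see also~\cite{lubotzky-shomroni}, which treats powers of groups of Lie type. Jezernik proved that a gap $\epsilon$ forces $\log f\le(d-1-\epsilon/160+o(1))\,n\log n$~\cite[Theorem~1.13]{jezernik}, so $\delta$ cannot be allowed to tend to $0$. For $f=1$, two generators were recently shown to suffice by Reiner~\cite{reiner}.

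Our groups act on sets fibred over the finite quotients of a fixed group $G$ with property (T). The permutations applied in the fibres are dictated by functions on the base. Arbitrary functions would destroy property (T), since two of them may differ at a single point. We therefore complete each function to a word in an expander code, in the sense of Tanner~\cite{tanner} and Sipser--Spielman~\cite{sipser-spielman}, and observe that the usual bound on the distance of such a code proves relative property (T). Codes were used to make semidirect products expand by Alon, Lubotzky and Wigderson~\cite{alw}. The use of elementary matrices and of row and column permutations inside alternating groups comes from~\cite{kassabov:alt}.

\subsection{Property (T)}
We refer to~\cite{bhv} for background, and use the following quantitative language. All groups are discrete and all representations are unitary. For a vector $v$ in a representation $\HH$ of $\Gamma$ and a subset $Q\subseteq\Gamma$, put
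\[
|Q|_v=\sup_{g\in Q}\|gv-v\|.
\]
We say that $Q$ \emph{controls} $H\subseteq\Gamma$, with constant $c$, if $|H|_v\le c|Q|_v$ for all $\HH$ and $v$. The group $\Gamma$ has \emph{property (T)} if some finite subset controls it, and then every finite generating set does. It has \emph{property $(\tau)$} if the same holds for the representations that factor through finite quotients. If a finite set controls a subgroup $H$, then the pair $(\Gamma,H)$ has \emph{relative property (T)}.

Control is transitive and is preserved by homomorphisms. It passes to inverses and to products of bounded length, since $|Q_1Q_2|_v\le|Q_1|_v+|Q_2|_v$. If $Q$ controls $H$ then $H\subseteq\langle Q\rangle$, as one sees in $\ell^2(\Gamma/\langle Q\rangle)$. For a subgroup $H$, the shortest vector in the closed convex hull of $Hv$ is fixed by $H$, so
\[
\dist(v,\HH^H)\le|H|_v\le2\dist(v,\HH^H).
\]
In particular, if $d$ elements control a finite group with constant $c$, then the normalized Laplacian of the Cayley graph has spectral gap at least $1/(2dc^2)$.

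\section{Angles}
We write $P_A$ for the orthogonal projection onto $\HH^A$. For subgroups $A,B$ of a group, let $\varepsilon(A,B)$ be the supremum of $\|P_AP_B\|$ over all representations of $\langle A,B\rangle$ without non-zero invariant vectors. The following criterion is a special case of~\cite[Theorem~1.2]{kassabov:t}, which refines~\cite{dymara-januszkiewicz} and~\cite{ershov-jaikin}. We include the short proof.

\begin{lemma}\label{lem:criterion}
Let $\Gamma$ be generated by subgroups $H_1,\dots,H_k$, and let $\eta>0$. If $\sum_{j\ne i}\varepsilon(H_i,H_j)\le1-\eta$ for every $i$, then $\bigcup_iH_i$ controls $\Gamma$ with constant $2\sqrt{k/\eta}$.
\end{lemma}
\begin{proof}
Put $Q_i=1-P_{H_i}$ and $\varepsilon_{ij}=\varepsilon(H_i,H_j)$. On the orthogonal complement of $\HH^{\langle H_i,H_j\rangle}$ we have $\|P_{H_i}+P_{H_j}\|\le1+\varepsilon_{ij}$. The spectrum of $Q_i+Q_j$ therefore lies in $\{0\}\cup[1-\varepsilon_{ij},2]$, so
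\[
Q_iQ_j+Q_jQ_i=(Q_i+Q_j)^2-(Q_i+Q_j)\ge-\varepsilon_{ij}(Q_i+Q_j).
\]
Summing over $i<j$ shows that $S=\sum_iQ_i$ satisfies $S^2\ge\eta S$. Its kernel is $\HH^\Gamma$, so $\eta\dist(v,\HH^\Gamma)^2\le\langle Sv,v\rangle\le\sum_i|H_i|_v^2$.
\end{proof}

We need three estimates on angles, of which the second is from~\cite[\S4]{ershov-jaikin}. Our convention is $[g,h]=g^{-1}h^{-1}gh$.

\begin{lemma}\label{lem:angles}
Let $A,B$ be subgroups of a group.
\begin{enumerate}
\item If $A$ normalizes $B$, then $\varepsilon(A,B)=0$.
\item If $A,B$ are elementary abelian $p$-groups and $[A,B]$ is central in $\langle A,B\rangle$, then $\varepsilon(A,B)\le p^{-1/2}$.
\item If $\langle A,B\rangle=(AB)^k$, then $\varepsilon(A,B)\le1-1/(8k^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The two projections commute, so their product is $P_{\langle A,B\rangle}$.

(2) The inequality $\|P_AP_B-P_{\langle A,B\rangle}\|\le p^{-1/2}$ passes to directed unions of subgroups, because the projections converge strongly. We may thus assume that $A$ and $B$, hence also $\langle A,B\rangle$, are finite, and that $\HH$ is irreducible and non-trivial. Then $[A,B]$ acts by scalars. Let $B_0$ be the subgroup of those $b\in B$ for which $[A,b]$ acts trivially. If $B_0=B$, the projections commute and $P_AP_B=0$. Otherwise, each $b\notin B_0$ maps $\HH^A$ to the eigenspace of a non-trivial character of $A$, so $P_AbP_A=0$. Therefore $\|P_AP_BP_A\|\le|B_0|/|B|\le1/p$.

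(3) If $\HH$ has no invariant vectors and $v\in\HH^A$ is a unit vector, then $1\le|(AB)^k|_v\le k|B|_v\le2k\dist(v,\HH^B)$. Thus $\|P_Bv\|^2\le1-1/(4k^2)$.
\end{proof}

Control by subgroups is also compatible with direct sums.

\begin{lemma}\label{lem:sums}
Suppose that, for every $n$, the finite group $K_n$ is controlled with constant $c$ by a union of subgroups $H_{n,0},\dots,H_{n,t}$. Then $K=\bigoplus_nK_n$ is controlled with constant $4c\sqrt{t+1}$ by the union of the subgroups $H_u=\bigoplus_nH_{n,u}$.
\end{lemma}
\begin{proof}
It suffices to treat finitely many summands. In a non-trivial isotypic representation of $K$, some $K_n$ has no invariant vectors, so every vector $v$ satisfies
\[
\|v\|\le|K_n|_v\le2c\max_u\dist(v,\HH^{H_{n,u}})\le2c\max_u\dist(v,\HH^{H_u}).
\]
Squaring and summing over the isotypic components of an arbitrary representation gives $\dist(v,\HH^K)^2\le4c^2\sum_u\dist(v,\HH^{H_u})^2$.
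\end{proof}

\section{Expander codes}\label{sec:codes}
Fix once and for all a prime $p>10^7$, and consider the Kac--Moody--Steinberg group (see~\cite{ershov-jaikin})
\[
G=\langle h_1,h_2,h_3\mid h_i^p,\ [[h_i,h_j],h_j]\text{ for all }i\ne j\rangle.
\]
It has property (T) by Lemmas~\ref{lem:criterion} and~\ref{lem:angles}(2). For every $a\in\F_p$, the assignment $h_i\mapsto h_i^a$ respects the relations and defines an endomorphism of $G$.

Sending $h_1,h_2,h_3$ to the elementary matrices $e_{12}(1),e_{23}(1),e_{31}(x)$ defines a homomorphism $G\to\SL_3(\F_p[x])$. The image contains $e_{32}(x)=[e_{31}(x),e_{12}(1)]$, and hence every $e_{12}(x^{j+1})=[[e_{12}(x^j),e_{23}(1)],e_{32}(x)]$. It is unitriangular modulo $x$, so its reductions modulo the powers of $x$ are finite $p$-groups of unbounded order. Refining their kernels, we obtain a chain of normal subgroups
\[
G=G_0>G_1>G_2>\cdots,\qquad[G:G_k]=p^k.
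\]

Our codes depend on a parameter $0<\rho\le1/4$. By property (T), the average of $1,h_1^{\pm1},h_2^{\pm1},h_3^{\pm1}$ has norm uniformly less than $1$ in the representations of $G$ without invariant vectors. A high power of this average gives a list $s_1,\dots,s_\ell\in G$, with $\ell\ge1/\rho$, such that
\begin{equation}\label{eq:gap}
\Bigl\|\frac1\ell\sum_{j=1}^\ell s_j\Bigr\|\le\frac\rho2
\end{equation}
in all these representations. Put $r=\lfloor\rho\ell\rfloor$, choose a power $q>\ell$ of $p$, and choose distinct $\alpha_1,\dots,\alpha_\ell\in\F_q^\times$. All these choices depend only on $\rho$.

\begin{definition}
Let $M$ be an $\F_q[G]$-module. The \emph{syndrome} of $(\phi_1,\dots,\phi_\ell)\in M^\ell$ is the element of $M^{2r}$ with coordinates
\[
\sum_j\alpha_j^i\,\phi_j\quad(0\le i<r),\qquad\sum_j\alpha_j^i\,s_j\phi_j\quad(r\le i<2r).
\]
A \emph{codeword} is an element of $M^\ell$ whose syndrome is zero.
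\end{definition}

These equations put no restriction on a single coordinate:

\begin{lemma}\label{lem:encoding}
Let $Y$ be a disjoint union of $G$-sets of the form $G/G_k$, and let $M=\F_q^Y$. Then every $\phi\in M$ is the last coordinate of a codeword.
\end{lemma}
\begin{proof}
We may work on one orbit $G/G_k$ at a time. Put $\phi_\ell=\phi$, and $\phi_j=0$ for $2r<j<\ell$. We are left with a system of $2r$ linear equations in $\phi_1,\dots,\phi_{2r}$, whose matrix has entries in $\F_q[G/G_k]$. Modulo the augmentation ideal it is a Vandermonde matrix. This ideal is nilpotent because $G/G_k$ is a $p$-group, so the matrix is invertible.
\end{proof}

On the other hand, the equations are strong enough to give relative property (T). The proof combines the distance estimate of~\cite{sipser-spielman} with the spectral measure method of~\cite{burger}.

\begin{thm}\label{thm:code}
Let $M$ be a countable $\F_q[G]$-module, let $\code\subseteq M^\ell$ be an $\F_q$-subspace consisting of codewords, and let $W_1,\dots,W_\ell$ be its coordinate projections. If the $W_j$ generate $M$ as a module, then $G\cup W_1\cup\dots\cup W_\ell$ controls $M$ in $M\rtimes G$, with constant $8/\rho$.
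\end{thm}
\begin{proof}
Identify the Pontryagin dual of $M$ with $\widehat M=\Hom_{\F_q}(M,\F_q)$ by means of the trace, and put
\[
E_j=\{\chi\in\widehat M:\chi(W_j)\ne0\},\qquad A=\bigcup_jE_j,\qquad B=\bigcup_js_jE_j.
\]
Note that $s_jE_j=\{\chi:\chi(s_jW_j)\ne0\}$. For $\chi\in\widehat M$ and $(\phi_j)\in\code$, each of the vectors $(\chi(\phi_j))_j$ and $(\alpha_j^r\chi(s_j\phi_j))_j$ satisfies $r$ Vandermonde equations. It is thus either zero or has at least $r+1>\rho\ell$ non-zero coordinates. It follows that every point of $A$ lies in more than $\rho\ell$ of the sets $E_j$, and every point of $B$ lies in more than $\rho\ell$ of the sets $s_jE_j$.

Let $\mu$ be an ergodic $G$-invariant probability measure on $\widehat M\setminus\{0\}$, and put $\eta=\frac1\ell\sum_j\mu(E_j)$. We have $\eta>0$, because the translates of the $E_j$ cover $\widehat M\setminus\{0\}$. By the previous paragraph, $\mu(A)$ and $\mu(B)$ are at most $\eta/\rho$. Applying~\eqref{eq:gap} to the functions of mean zero in $L^2(\mu)$, we get
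\[
\eta\le\frac1\ell\sum_j\mu(s_jA\cap B)\le\mu(A)\mu(B)+\frac\rho2\sqrt{\mu(A)\mu(B)}\le\frac{\eta^2}{\rho^2}+\frac\eta2,
\]
so $\eta\ge\rho^2/2$. By ergodic decomposition, the same bound holds for every $G$-invariant probability measure on $\widehat M\setminus\{0\}$.

Now let $v$ be a vector in a representation $\HH$ of $M\rtimes G$. Since $\HH^M$ is a subrepresentation, we may assume that it is zero. Put $w=P_Gv$, so that $\|v-w\|\le|G|_v$. The spectral measure of $w$ for the action of $M$ is $G$-invariant, has total mass $\|w\|^2$, and gives mass $0$ to $\{0\}$. It gives mass $\dist(w,\HH^{W_j})^2$ to $E_j$. For some $j$ we therefore have
\[
\|w\|\le\frac{\sqrt2}\rho\dist(w,\HH^{W_j})\le\frac{\sqrt2}\rho\bigl(|W_j|_v+|G|_v\bigr),
\]
and we conclude from $|M|_v\le2\|v\|\le2\|w\|+2|G|_v$.
\end{proof}

\section{Permutation groups}\label{sec:groups}
We keep $\rho$ and the choices of \S\ref{sec:codes}, and write $[m]=\{1,\dots,m\}$. A \emph{shape} is one of the finitely many sets
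\[
\Omega=(\F_p^2\times[m])\sqcup[j],\qquad q^3\le m<pq^3,\quad0\le j\le p^2.
\]
The points of $[j]$ are called \emph{extra}. For $a\in\F_p$, \emph{row $a$} of $\Omega$ consists of the points $(a,b,z)$, together with the extra points if $a=0$. We identify $\F_q^3$ with the subset $\{(1,0)\}\times[q^3]$ of row $1$, in the same way for all shapes. This embeds $\SL_3(\F_q)$ in $\Alt(\Omega)$.

Put $n_0=p^2q^3$. The \emph{level} of an integer $n\ge n_0$ is the $k$ for which $p^kn_0\le n<p^{k+1}n_0$. Taking $m=\lfloor n/p^{k+2}\rfloor$ and distributing the remainder as extra points, we fix for each $n\ge n_0$ an $n$-element set
\[
X_n=\{(y,\omega):y\in G/G_k,\ \omega\in\Omega_y\},
\]
where the $\Omega_y$ are shapes with the same $m$.

Now let $(n_i)_{i\in I}$ be a countable family of integers $\ge n_0$. Let $X^i$ be a copy of $X_{n_i}$, with base $Y^i=G/G_{k_i}$, and put $X=\bigsqcup_iX^i$ and $Y=\bigsqcup_iY^i$. The group $G$ acts on $Y$ by translation, and on functions by $(g\phi)(y)=\phi(g^{-1}y)$. We also let it act on $X$, writing $\bar g$ for the permutation induced by $g$: the extra points are fixed, and
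\[
\bar h_\nu(y,a,b,z)=(h_\nu^ay,a,b,z)\qquad(\nu=1,2,3).
\]
This is an action because $h_\nu\mapsto h_\nu^a$ is an endomorphism of $G$. The $\bar h_\nu$ have odd order, so they are even on each $X^i$.

Let $D\subseteq\F_q^Y$ be a $G$-invariant unital $\F_q$-subalgebra. Call a map on $Y$ \emph{measurable} if it takes finitely many values and the indicator functions of its fibres lie in $D$. Since $\phi^{q-1}$ is the indicator function of the support of $\phi$, the measurable maps $Y\to\F_q$ are exactly the elements of $D$. We call $D$ \emph{admissible} if $y\mapsto\Omega_y$ is measurable.

\begin{definition}
Let $D$ be admissible. We denote by $V(D)$ the group of permutations $(y,\omega)\mapsto(y,\theta(y)\omega)$ of $X$, where $\theta(y)\in\Alt(\Omega_y)$ and $\theta$ is measurable. We set
\[
\Gamma(D)=\langle V(D),\bar h_1,\bar h_2,\bar h_3\rangle\le\prod_{i\in I}\Alt(X^i).
\]
\end{definition}

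Let $V_0\le V(D)$ be the finite subgroup in which $\theta(y)$ depends only on $\Omega_y$, and put $\Sigma=V_0\cup\{\bar h_1,\bar h_2,\bar h_3\}$. For $\phi\in D$, let $e_{\mu\nu}(\phi)\in V(D)$ act over $y$ by the elementary matrix $e_{\mu\nu}(\phi(y))\in\SL_3(\F_q)$. The action of $G$ on row $1$ is untwisted, so
\begin{equation}\label{eq:equivariant}
\bar g\,e_{\mu\nu}(\phi)\,\bar g^{-1}=e_{\mu\nu}(g\phi).
\end{equation}
Each $\Alt(\Omega)$ is simple, so it is a product of finitely many conjugates of $e_{12}(\F_q)$. Fix such a factorization for each element of each $\Alt(\Omega)$ and apply it fibre by fibre. This gives $g_1,\dots,g_s\in V_0$, with $s$ depending only on $\rho$, such that
\begin{equation}\label{eq:vertical}
V(D)=\bigl(g_1e_{12}(D)g_1^{-1}\bigr)\cdots\bigl(g_se_{12}(D)g_s^{-1}\bigr).
\end{equation}
Finally, let $\tau\in V_0$ act in each fibre by $(a,b,z)\mapsto(a+b,b,z)$, fixing the extra points. A direct computation gives
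\begin{equation}\label{eq:shear}
[\bar h_\nu,\tau]\colon(y,a,b,z)\mapsto(h_\nu^by,a,b,z).
\end{equation}

\begin{thm}\label{thm:t}
Let $\code\subseteq(\F_q^Y)^\ell$ be a countable $\F_q$-subspace consisting of codewords, with coordinate projections $W_1,\dots,W_\ell$. Let $D$ be the unital algebra generated by the $G$-translates of the $W_j$, and assume that it is admissible. Then
\[
\Sigma\cup e_{12}(W_1)\cup\dots\cup e_{12}(W_\ell)
\]
controls $\Gamma(D)$, with a constant that depends only on $\rho$. In particular, if $\code$ is finite then $\Gamma(D)$ has property (T).
\end{thm}

\noindent We first need two factorizations of alternating groups.

\begin{lemma}\label{lem:overlap}
Let $A,B$ be finite sets with $|A\cap B|\ge\max(2,|A\setminus B|)$. Then $\Alt(A\cup B)=\Alt(B)\Alt(A)\Alt(B)$.
\end{lemma}
\begin{proof}
Let $g\in\Alt(A\cup B)$. Choose $b\in\Sym(B)$ such that $bg(A\setminus B)\subseteq A$, and then $a\in\Sym(A)$ such that $abg$ fixes $A\setminus B$ pointwise. At each step we may compose with a transposition in $A\cap B$, so $b$ and $a$ can be taken even. Then $abg\in\Alt(B)$.
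\end{proof}

\begin{lemma}\label{lem:rows}
Let $\Omega$ be a shape, let $R$ be the product of the alternating groups of its rows, and put $R'=\tau R\tau^{-1}$. Then $\Alt(\Omega)=(RR')^4$.
\end{lemma}
\begin{proof}
Assume first that there are no extra points. Define $\tilde R$ and $\tilde R'$ like $R$ and $R'$, with symmetric groups in place of alternating ones. Call \emph{columns} the sets $\{(a,a-a',z):a\in\F_p\}$. Each column meets each row once, and lies in the image under $\tau$ of row $a'$.

A permutation $g$ of $\Omega$ defines a regular bipartite multigraph on two copies of the set of rows, with an edge from the row of $\omega$ to the row of $g\omega$ for each $\omega$. By K\H{o}nig's theorem it splits into perfect matchings, which we index by the columns. Move each $\omega$ within its row to the column of its matching, then within that column to the row of $g\omega$, and then within that row to $g\omega$. This shows that $\Sym(\Omega)=\tilde R\tilde R'\tilde R$.

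To correct parities, choose a transposition $t_{a,a'}$ in the intersection of row $a$ with the image under $\tau$ of row $a'$. These transpositions commute. The group $E$ generated by the $t_{a,a}$ normalizes $R$ and $R'$, and $\tilde R=RE$ and $\tilde R'=R'E$. Hence $\Sym(\Omega)=RR'RE$. An even element of $E$ is a product of terms
\[
t_{a,a}t_{a',a'}=(t_{a,a}t_{a,a'})(t_{a,a'}t_{a',a'}),
\]
whose first factors lie in $R$ and whose second factors lie in $R'$, so it belongs to $RR'$. Thus $\Alt(\Omega)=(RR')^2$.

In general, apply Lemma~\ref{lem:overlap} with $A$ equal to row $0$ and $B=\F_p^2\times[m]$. It gives $\Alt(\Omega)=(RR')^2R(RR')^2=(RR')^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:t}]
In this proof, ``controlled'' means controlled by the set in the statement, with a constant depending only on $\rho$. The image of $G$ is controlled because $G$ has property (T).

Let $M$ be the module generated by the $W_j$. By~\eqref{eq:equivariant}, the map $(\phi,g)\mapsto e_{12}(\phi)\bar g$ is a homomorphism $M\rtimes G\to\Gamma(D)$, so $e_{12}(M)$ is controlled by Theorem~\ref{thm:code}. Put $M'=M+\F_q$. Since $V_0$ contains $\SL_3(\F_q)$, the three groups $e_{12}(M')$, $e_{23}(M')$ and $e_{31}(M')$ are controlled. By Lemmas~\ref{lem:criterion} and~\ref{lem:angles}(2), so is the group $E$ that they generate.

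The group $E$ contains $\SL_3(\F_q)$, so the set $\{\phi\in D:e_{\mu\nu}(\phi)\in E\}$ does not depend on $(\mu,\nu)$. This set contains $M'$, and it is a ring because $[e_{12}(\phi),e_{23}(\psi)]=e_{13}(\phi\psi)$. It is therefore all of $D$. By~\eqref{eq:vertical}, the group $V(D)$ is controlled.

Let $K\le V(D)$ consist of the elements that act on each row of each fibre by an even permutation of that row, and put $T=\langle\tau\rangle$ and $H_\nu=\langle\bar h_\nu\rangle$. These five subgroups are controlled, and their angles are as follows.
\begin{itemize}
\item Applying Lemma~\ref{lem:rows} fibre by fibre gives $V(D)=(K\tau K\tau^{-1})^4=(KT)^8$. Hence $\varepsilon(K,T)\le1-1/512$.
\item The element $\bar h_\nu$ fixes row $0$ pointwise, extra points included, and moves row $a$ by the translation $h_\nu^a$ of the base. Since $D$ is $G$-invariant, $H_\nu$ normalizes $K$. Hence $\varepsilon(K,H_\nu)=0$.
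\item The commutator~\eqref{eq:shear} commutes with $\bar h_\nu$ and with $\tau$. Hence $\varepsilon(T,H_\nu)\le p^{-1/2}$.
\item By the relations of $G$, we have $\varepsilon(H_\mu,H_\nu)\le p^{-1/2}$ for $\mu\ne\nu$.
\end{itemize}
The five subgroups generate $\Gamma(D)$, and $3p^{-1/2}<1/1024$, so Lemma~\ref{lem:criterion} applies with $\eta=1/1024$.
\end{proof}

\section{Alternating quotients}
The algebra $D$ need only isolate one point of $Y^i$ for $\Gamma(D)$ to contain the corresponding factor.

\begin{lemma}\label{lem:points}
If an admissible algebra $D$ contains the indicator function of a point of $Y^i$, then $\Gamma(D)$ contains $\Alt(X^i)$.
\end{lemma}
\begin{proof}
By translation, $D$ contains the indicator function of every $y\in Y^i$. So $\Gamma(D)$ contains the alternating group of the fibre $F_y\subseteq X^i$ over $y$, and its conjugates $\Alt(\bar h_\nu F_y)$. The set $\bar h_\nu F_y$ meets $F_y$ in row $0$ and $F_{h_\nu y}$ in row $1$. The alternating groups of two intersecting sets of size at least $3$ generate the alternating group of their union, and the claim follows because $G$ is transitive on $Y^i$.
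\end{proof}

To identify profinite completions we use the frames of~\cite{kassabov-nikolov}. Let $(S_i)_{i\in I}$ be a family of non-abelian finite simple groups, with finitely many of each order, and put $N=\bigoplus_iS_i$. A \emph{frame} is a finitely generated group $\Gamma$ with $N\le\Gamma\le\prod_iS_i$ such that $\Gamma/N$ has no non-trivial finite quotient.

The profinite completion of a frame is $\prod_iS_i$. Indeed, a normal subgroup $H$ of finite index contains $S_i$ for all $i$ outside a finite set $I_0$. We have $\Gamma=\prod_{i\in I_0}S_i\times\Gamma'$, where $\Gamma'$ is the kernel of the projection. Since $H$ contains $N\cap\Gamma'$ and $\Gamma'/(N\cap\Gamma')\cong\Gamma/N$, it contains $\Gamma'$.

\begin{coro}\label{coro:main}
If $f(n)\le C^n$ for all $n\ge5$, then $\prod_{n\ge5}\Alt(n)^{\times f(n)}$ has a frame with property (T).
\end{coro}
\begin{proof}
Take $\rho=1/4$. The factors with $n<n_0$ form a finite group, which we may add at the end as a direct factor. Apply the construction of \S\ref{sec:groups} to a family $(n_i)_{i\in I}$ in which each $n\ge n_0$ occurs $f(n)$ times.

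The integers of level $k$ are less than $p^{k+1}n_0$. There is thus a $t$, independent of $k$, such that at most $q^{tp^k}$ indices have level $k$. We consider the following finitely many functions $Y\to\F_q$:
\begin{itemize}
\item the indicator functions of the sets $\{y:\Omega_y=\Omega\}$;
\item the indicator function $o$ of the set of base points, where the base point of $Y^i=G/G_{k_i}$ is the trivial coset;
\item functions $w_1,\dots,w_t$ such that the restrictions of $(w_1,\dots,w_t)$ to the different $Y^i$ of level $k$ are pairwise distinct maps $G/G_k\to\F_q^t$;
\item the function $\xi$ given on $G/G_k$ by $\xi(y)=(-1)^j$, where $j\le k$ is maximal such that $y\in G_j/G_k$.
\end{itemize}
Complete each of them to a codeword by Lemma~\ref{lem:encoding}, and let $\code$ be the span of these codewords. The resulting algebra $D$ is admissible, and $\Gamma=\Gamma(D)$ has property (T) by Theorem~\ref{thm:t}. It remains to show that $\Gamma$ is a frame.

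For $g\in G_k\setminus G_{k+1}$, the product $o\cdot(go)$ is the indicator function of the base points of level at most $k$. So $D$ contains the indicator function of the finite set of base points of level exactly $k$. The translates of $w_1,\dots,w_t$ separate these points, so $D$ contains the indicator function of each one. By Lemma~\ref{lem:points}, $\Gamma$ contains $N=\bigoplus_i\Alt(X^i)$.

Let $H\ge N$ be a normal subgroup of finite index in $\Gamma$, and put
\[
J=\{\phi\in D:e_{12}(\phi)\in H\},\qquad L=\{g\in G:\bar g\in H\}.
\]
The commutator relations between elementary matrices show that $J$ is an ideal of $D$. It contains the finitely supported functions. By~\eqref{eq:equivariant}, it is $G$-invariant and contains $\xi-l\xi$ for all $l\in L$.

Since $L$ has finite index in $G$, the chain $LG_k$ stabilizes, so $G_j\subseteq LG_{j+2}$ for some $j$. Let $y$ have level $k\ge j+2$. Choose $g\in G$ such that $gy\in(G_j\setminus G_{j+1})/G_k$, and then $l\in L$ such that $lgy\in(G_{j+1}\setminus G_{j+2})/G_k$. These conditions only involve cosets of $G_{j+2}$, so $g$ and $l$ can be taken from finite sets independent of $y$. The function $g^{-1}(\xi-l^{-1}\xi)\in J$ takes the value $\xi(gy)-\xi(lgy)=\pm2$ at $y$.

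We have thus found $\phi_1,\dots,\phi_s\in J$ whose common zeros have level less than $j+2$, and so are finite in number. The product $\prod_u(1-\phi_u^{q-1})$ is finitely supported, and is congruent to $1$ modulo $J$. Hence $J=D$, and $H$ contains $V(D)$ by~\eqref{eq:vertical}. It then contains the commutator~\eqref{eq:shear}. This commutator is conjugate to $\bar h_\nu$ by the element of $V_0$ that acts as $(a,b,z)\mapsto(b,-a,z)$. Therefore $H=\Gamma$.
\end{proof}

\section{Larger powers}
So far each generator stores a bounded number of bits at each point, whereas a permutation of $n$ points stores about $\log n$. We now let the values of permutations be the symbols of our codewords.

Given a set $I\subseteq\Sym(n)^t$ of $t$-tuples, let $\gamma_1,\dots,\gamma_t\in\Sym(n)^I$ be the tautological elements: the coordinate of $\gamma_u$ at $i\in I$ is the $u$th entry $i_u$ of $i$. Let $\Delta$ be the diagonal copy of $\Alt(n)$ in $\Alt(n)^I$.

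\begin{thm}\label{thm:subset}
For all $t\ge1$ and $\delta>0$ there is a constant $c$ such that the following holds for all large $n$. Every non-empty set $\mathcal T\subseteq\Sym(n)^t$ has a subset $I$ with $|I|\ge|\mathcal T|/(n!)^\delta$ for which
\[
\Delta\cup\gamma_1^{-1}\Delta\gamma_1\cup\dots\cup\gamma_t^{-1}\Delta\gamma_t
\]
controls $\Alt(n)^I$ with constant $c$.
\end{thm}
\begin{proof}
Choose $\rho\le1/4$ with $5\rho t<\delta$. Below, ``bounded'' means bounded in terms of $\rho$ and $t$. Identify $[n]$ with $X_n$, let $B=G/G_k$ be its base, and put $P=\F_p^2\times[m]$. The size of $P$ is bounded, and $X_n$ consists of the \emph{sheets} $B\times\{\omega\}$ with $\omega\in P$, and of fewer than $p^2|B|$ extra points. Let $Z$ be the union of the extra points and of three fixed sheets $\omega_0,\omega_1,\omega_2$. Then $|Z|\le(p^2+3)|B|\le n/q\le\rho n$.

We choose $I$ by applying the pigeonhole principle twice. First, we keep a set of tuples $i$ for which the restriction of each $i_u$ to $Z$, and the image under $i_u$ of each sheet, do not depend on $i$. This costs a factor of at most $n^{\rho tn}(|P|+1)^{tn}$. Fix one such tuple $i'$, and replace each entry $i_u$ by $(i'_u)^{-1}i_u$. This does not change the groups $\gamma_u^{-1}\Delta\gamma_u$. Now $i_u$ fixes $Z$ pointwise, and acts on each sheet $\omega$ by a permutation $\pi^i_{u,\omega}$ of $B$.

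Next, fix an injection $(\lambda_1,\dots,\lambda_e)\colon B\to\F_q^e$ with $q^e\le qn$. Arrange the pairs $(u,\omega)\in[t]\times P$ into lists of length $\ell$, repeating some pairs to fill the last list. There are at most $2t|P|/\ell$ lists, since $|P|\ge q>\ell$. For each tuple $i$, each list and each $\nu\le e$, the functions $\lambda_\nu\circ\pi^i_{u,\omega}$ form an element of $(\F_q^B)^\ell$. The number of possibilities for the family of all their syndromes is at most
\[
\bigl(q^{2r|B|}\bigr)^{2et|P|/\ell}\le(qn)^{4\rho tn}.
\]
Let $I$ be a largest set of remaining tuples that all have the same syndromes. In total we have lost a factor $n^{5\rho tn}\exp(O(n))$, which is at most $(n!)^\delta$ for large $n$.

Apply the construction of \S\ref{sec:groups} with $n_i=n$ for all $i\in I$, so that $Y=I\times B$. Call a function on $Y$ \emph{diagonal} if it does not depend on $i$, and define $\pi_{u,\omega}\colon Y\to B$ by $\pi_{u,\omega}(i,y)=\pi^i_{u,\omega}(y)$. Fix $i''\in I$. By the choice of $I$, for each list and each $\nu$ the functions
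\[
(i,y)\mapsto\lambda_\nu(\pi^i_{u,\omega}(y))-\lambda_\nu(\pi^{i''}_{u,\omega}(y))
\]
form a codeword. Let $\code$ be spanned by these codewords and by all codewords with diagonal coordinates.

By Lemma~\ref{lem:encoding}, the corresponding algebra $D$ contains all diagonal functions. It is thus admissible, and contains all $\lambda_\nu\circ\pi_{u,\omega}$. Distinct tuples $i$ differ in some value $\pi^i_{u,\omega}(y)$, and $G$ is transitive on $B$, so $D$ separates the points of $Y$. Hence $D=\F_q^Y$, and $\Gamma(D)=\Alt(n)^I$ by Lemma~\ref{lem:points}.

By Theorem~\ref{thm:t}, it now suffices to write the elements of $\Sigma$ and of the $e_{12}(W_j)$ as words of bounded length in $\Delta$ and the $\gamma_u^{-1}\Delta\gamma_u$. Both $\Sigma$ and the $e_{12}(\psi)$ with $\psi$ diagonal lie in $\Delta$. Each element of $W_j$ is the sum of a diagonal function and of one function $\psi\circ\pi_{u,\omega}$ for each list, with $\psi\in\F_q^B$. So we need only treat $e_{12}(\psi\circ\pi)$ for $\pi=\pi_{u,\omega}$.

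If $\omega$ is one of $\omega_0,\omega_1,\omega_2$, then $\psi\circ\pi$ is diagonal. Otherwise, let $\sigma\in\Delta$ permute the sheets by $(\omega\ \omega_0)(\omega_1\ \omega_2)$ without changing the coordinate in $B$. In each factor, $\sigma\cdot\gamma_u^{-1}\sigma\gamma_u$ acts by $\pi$ on the sheet $\omega$, by $\pi^{-1}$ on the sheet $\omega_0$, and trivially elsewhere. Conjugating by even permutations of the sheets, we may move $\omega$ to any sheet in $\F_q^3\subseteq P$, and $\omega_0$ to a sheet outside $\F_q^3$. A product $\kappa$ of $q^3$ such conjugates acts by $\pi$ on every sheet in $\F_q^3$. Then $e_{12}(\psi\circ\pi)=\kappa^{-1}e_{12}(\psi)\kappa$.
\end{proof}

The conclusion of Theorem~\ref{thm:subset} passes to subsets of $I$, by projection.

\begin{coro}\label{coro:tau}
The product $\prod_{n\ge5}\Alt(n)^{\times f(n)}$ is the profinite completion of a finitely generated group with property $(\tau)$ if and only if $f(n)\le(n!)^C$ for some $C$ and all $n\ge5$.
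\end{coro}
\begin{proof}
The condition is necessary by Hall's count. For the converse, we may assume that $C$ is a positive integer. Apply Theorem~\ref{thm:subset} with $t=C+1$, $\delta=1$ and $\mathcal T=\Sym(n)^t$. For all $n$ at least some $n_1$, we obtain a set $I_n$ with $f(n)$ elements that satisfies its conclusion. As before, the factors with $n<n_1$ may be ignored.

By Corollary~\ref{coro:main}, the product $\prod_{n\ge n_1}\Alt(n)$ has a frame $\Lambda$ with property (T). Let $\Lambda_0$ be its diagonal image in $\prod_n\Alt(n)^{I_n}$. Combine the tautological elements for the various $n$ into elements $\gamma_u\in\prod_n\Sym(n)^{I_n}$, and put
\[
\Lambda_u=\gamma_u^{-1}\Lambda_0\gamma_u,\qquad\Gamma=\langle\Lambda_0,\dots,\Lambda_t\rangle,\qquad N=\bigoplus_n\Alt(n)^{I_n}.
\]
The group $\Lambda$ contains $\bigoplus_n\Alt(n)$. By Theorem~\ref{thm:subset} and Lemma~\ref{lem:sums}, the group $\Gamma$ therefore contains $N$, and $\bigcup_u\Lambda_u$ controls $N$. Each $\Lambda_u$ has property (T), so a finite generating set of $\Gamma$ controls $N$.

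The group $\Gamma/N$ is generated by quotients of $\Lambda/\bigoplus_n\Alt(n)$, so it has no non-trivial finite quotient. Thus $\Gamma$ is a frame, and $N$ maps onto every finite quotient of $\Gamma$. Since $N$ is controlled by a finite set, $\Gamma$ has property $(\tau)$.
\end{proof}

To get the best exponent for a given number of generators, we must obtain $\Delta$ while prescribing only a small part of the second generator. We use a theorem of Liebeck and Shalev~\cite[Theorem~1.1]{liebeck-shalev}: there is an absolute constant $c_0$ such that, if $S$ is a conjugation-invariant subset of a non-abelian finite simple group $A$ and $|S|>1$, then $S^j=A$ for all $j\ge c_0\log|A|/\log|S|$.

\begin{lemma}\label{lem:seed}
For every $\delta>0$ there is a constant $c$ such that, for all large $n$, there are $a,b_0\in\Alt(n)$ and $Z\subseteq[n]$ with $|Z|\le\delta n$ having the following property. If $I$ is finite and all coordinates of $b\in\Alt(n)^I$ agree with $b_0$ on $Z$, then $b$ and the diagonal element $a$ control $\Delta$ with constant $c$.
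\end{lemma}
\begin{proof}
By Corollary~\ref{coro:main} or~\cite{kassabov:alt}, every $\Alt(2m)$ is controlled by boundedly many elements, with a bounded constant. For $m$ large and $m\le z\le2m$, the products of $\lfloor z/3\rfloor$ disjoint $3$-cycles form a set of size at least $|\Alt(2m)|^{1/4}$. By the theorem of Liebeck and Shalev, $\Alt(2m)$ is then controlled by $J$ such products $x_1,\dots,x_J$, where $J\ge2$ and the constant are absolute.

Choose $L\equiv1\pmod6$ with $L\ge\max(2J+2,2J/\delta)$, and put $m=\lfloor n/(L+1)\rfloor$. Partition $[n]$ into blocks $B_0,\dots,B_{L-1}$ of size $m$ and a set $Z_0$ of size $z$; for large $n$ we have $m\le z\le2m$. Let $a$ act on the union of the blocks with order $L$, sending $B_j$ to $B_{j+1}$, and act on $Z_0$ as a product $x'_0$ of $\lfloor z/3\rfloor$ disjoint $3$-cycles. Then $a$ is even and $a^L=x'_0$.

View $x_1,\dots,x_J$ as elements of $\Alt(B_0\cup B_1)$, and put $x'_j=a^{2j}x_ja^{-2j}$. Choose a set $Z_j\subseteq B_{2j}\cup B_{2j+1}$ of size $z$ that contains the support of $x'_j$. The sets $Z_0,\dots,Z_J$ are disjoint. So there is $b_0\in\Alt(n)$ that maps $Z_{j-1}$ onto $Z_j$ and conjugates $x'_{j-1}$ to $x'_j$, for $1\le j\le J$. Put $Z=Z_0\cup\dots\cup Z_{J-1}$, so that $|Z|\le2Jm\le\delta n$.

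Now identify $\Alt(n)$ with $\Delta$. For $b$ as in the statement we have $b^ja^Lb^{-j}=x'_j$. Hence $\{a,b\}$ controls the $x_j$, then $\Alt(B_0\cup B_1)$, and then all the $\Alt(B_j\cup B_{j+1})$. By repeated use of Lemma~\ref{lem:overlap}, it controls $\Alt(B_0\cup\dots\cup B_{L-1})$. It therefore controls $b^{-1}\Alt(Z_1\cup Z_2)b=\Alt(Z_0\cup Z_1)$, and one more use of Lemma~\ref{lem:overlap} gives $\Delta$. All constants depend only on $L$.
\end{proof}

\begin{coro}\label{coro:expanders}
For all $d\ge2$ and $\delta>0$ there is $\epsilon>0$ such that, for all large $n$ and all $1\le f\le(n!)^{d-1-\delta}$, the group $\Alt(n)^{\times f}$ has a generating $d$-tuple whose Cayley graph has spectral gap at least $\epsilon$.
\end{coro}
\begin{proof}
We may assume $\delta<1$. Take $a,b_0,Z$ from Lemma~\ref{lem:seed}, applied with $\delta/3$. Let $\mathcal T\subseteq\Alt(n)^{d-1}$ consist of the tuples whose first entry agrees with $b_0$ on $Z$. For large $n$,
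\[
|\mathcal T|\ge(n!/2)^{d-1}n^{-\delta n/3}\ge(n!)^{d-1-\delta/2}.
\]
Theorem~\ref{thm:subset}, applied with $t=d-1$ and $\delta/2$, gives a subset $I\subseteq\mathcal T$ of size $f$ satisfying its conclusion. The elements $a,\gamma_1,\dots,\gamma_{d-1}$ lie in $\Alt(n)^I$. They control $\Delta$, hence the groups $\gamma_u^{-1}\Delta\gamma_u$, and hence $\Alt(n)^I$, with a constant depending only on $d$ and $\delta$.
\end{proof}

\begin{remark}
Wigderson asked how many irreducible representations of degree at most $k$ a finite group can have if it has $d$ generators with spectral gap $\epsilon$, and in particular whether this number is $\exp(O(k))$; see~\cite[Question~1.2]{jezernik}. Jezernik proved the upper bound $\exp((d-1)k\log k+O_\epsilon(dk))$~\cite[Theorem~1.3]{jezernik}. The group $\Alt(k+1)^{\times f}$ has at least $f$ irreducible representations of degree $k$. So Corollary~\ref{coro:expanders} shows that the logarithm is needed, and that the coefficient $d-1$ is approached as $\epsilon\to0$.
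\end{remark}

For property (T), the range between $\log f(n)=O(n)$ and $\log f(n)=O(n\log n)$ remains open. In the proof of Corollary~\ref{coro:tau} the pair $(\Gamma,N)$ has relative property (T), but we have no control over $\Gamma/N$.

Any improvement of Corollary~\ref{coro:main} would have a combinatorial consequence. Suppose that a group with property (T) maps onto $\Alt(n)^{\times f(n)}$ for all $n$, with $f(n)^{1/n}$ unbounded. By~\cite[Theorem~6.7]{shalom} it is a quotient of a finitely presented group with property (T). The latter has $f(n)$ non-isomorphic transitive actions on $n$ points, and their stabilizers have finite abelianization. A graph of bounded degree has only exponentially many labellings by generators. The Schreier graphs would therefore be superexponentially many connected graphs of bounded degree whose first rational homology is spanned by cycles of bounded length. Gromov asked in~\cite{gromov} whether the number of such graphs is at most exponential, with the fundamental group or integral homology in place of rational homology. If the answer is positive for rational homology, then the Main theorem is optimal.

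\end{document}
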